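\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\p{\partial}\def\f{\frac}\def\al{\alpha}\def\be{\beta}\def\de{\delta}
\def\De{\Delta}\def\ga{\gamma}\def\ka{\kappa}\def\la{\lambda}\def\na{\nabla}
\def\om{\omega}\def\ve{\varepsilon}\def\vt{\vartheta}\def\ze{\zeta}
\def\R{\mathbb R}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cD{\mathcal D}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cH{\mathcal H}\def\lx{\lessapprox}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Non-uniqueness below $H^3$ for the 3D quasilinear wave equation
$-\big(1+(\p_t\phi)^p\big)\p_t^2\phi+\De\phi=0$}
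\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every even $p\ge2$ and every $\sigma<3$, we construct arbitrarily small, compactly supported data in $H^\sigma\times H^{\sigma-1}(\R^3)$ for which the equation in the title has two distinct solutions in $C_tH^\sigma$. Both are classical for $t>0$ and conserve energy, and their first derivatives lie in $C^\al$ for all $\al<1$. Thus uniqueness fails above the scaling exponent $5/2$, up to the Smith--Tataru exponent $3$, without shocks and without an external force.
\end{abstract}

\noindent{\bf Keywords:} Quasilinear wave equation, non-uniqueness, short pulse, parametric instability, wave action

\noindent{\bf Mathematics Subject Classification:} 35L72, 35A02, 35L65

\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{main}
-\big(1+(\p_t\phi)^p\big)\p_t^2\phi+\De_x\phi=0,\qquad(\phi,\p_t\phi)(0,x)=(\phi_0,\phi_1)(x),\quad x\in\R^3,
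\end{equation}
where $p\ge2$ is even. The equation is strictly hyperbolic at every state and has a convex conserved energy.

Consider first short pulses of width $\de$ with $|\p\phi|\sim\de^{1-\ve_0}$. For incoming pulses with $p=2$ and $\ve_0=\f12$, Miao and Yu \cite{MY} proved shock formation. For outgoing pulses, Ding, Lu and Yin \cite{DLY} proved global existence when $p>1/(1-\ve_0)$, and Lu and Yin \cite{LY} obtained shocks in the remaining range under a condition on the profile. For such data, $\p\phi$ is bounded uniformly in $\de$ in $C^{1-\ve_0}$ but not in $C^1$. These works therefore describe special solutions below the Lipschitz level, and the only obstruction they meet is the shock.

For general data, the scale invariant space is $\dot H^{5/2}$. If $\sigma>3$, the theorem of Smith and Tataru \cite{ST} gives a local $H^\sigma$ solution with $\p^2\phi\in L^2_tL^\infty_x$. By the argument of Dafermos and DiPerna \cite{Da,Di}, it is unique among Lipschitz solutions obeying the energy inequality. For $\sigma\le3$, local existence can fail for equations of this type because a shock forms at once, see Lindblad \cite{Li} and also \cite{ACY}. This leaves open a basic question: {\it if no shock forms, do the data determine the solution?} The answer is no.

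\begin{theorem}\label{thm}
Let $p\ge2$ be even and $\f52<\sigma<3$. There are compactly supported data $(\phi_0,\phi_1)$, arbitrarily small in $H^\sigma\times H^{\sigma-1}$, a time $T_*>0$, and two solutions
$$\phi^{(0)},\phi^{(1)}\in C([0,T_*];H^\sigma(\R^3))\cap C^1([0,T_*];H^{\sigma-1}(\R^3))$$
of \eqref{main} such that
\begin{itemize}
\item[(1)] both are $C^2$ on $([0,T_*]\times\R^3)\setminus\{(0,0)\}$;
\item[(2)] $\p\phi^{(0)},\p\phi^{(1)}\in C^\al([0,T_*]\times\R^3)$ for every $\al<1$;
\item[(3)] they agree for $|x|\ge t$ and differ in every neighborhood of $(0,0)$.
\end{itemize}
\end{theorem}

\begin{remark}
By \cite{ST,Da,Di}, the theorem is false for $\sigma>3$, and (2) cannot be improved to a Lipschitz bound. The endpoint $\sigma=3$ and odd $p$ are not treated here.
\end{remark}

\begin{remark}
In the unknowns $(\p_t\phi+\f{(\p_t\phi)^{p+1}}{p+1},\na_x\phi)$, \eqref{main} is a system of conservation laws with a strictly convex entropy. By (1) and (2), both solutions satisfy every entropy inequality with equality, so no entropy or shock admissibility condition distinguishes them.
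\end{remark}

\begin{remark}
Convex integration gives non-uniqueness at much lower regularity, for conservation laws \cite{CDK,CVY} and for wave equations (see \cite{QZ} and its references). The works closest in method are the recent cascade constructions for incompressible fluids by Hou, Qin, Song and Zhang \cite{H1,H2} and Choi \cite{Ch}. In particular, \cite{H2} also amplifies a perturbation at each scale and passes it to the next through a quadratic stress. The use of ever faster oscillations to destroy uniqueness goes back to the linear examples of \cite{CJS}. The transverse instability of counterpropagating waves is known in optics \cite{FP}.
\end{remark}

Let us describe the proof. A plane wave with a slightly non-Lipschitz front crosses a smooth plane wave moving the other way. In characteristic coordinates $(s,t)$, with $y\in\R^2$ the transverse variable, a perturbation obeys to leading order
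\begin{equation}\label{model}
w_{st}-m\De_yw+\p_s\Big(\f{K'}{2m^2}w_s^2\Big)=0,\qquad m=A(s)+K(t).
\end{equation}
Here $m$ plays the role of the inverse foliation density in \cite{MY,DLY}. The first wave determines $A$ and the second determines $K$. Since $p$ is even, $K$ can oscillate. We keep $K>0$ for $t>0$, so no shock forms. On a sequence of rectangles shrinking to the origin, $A$ and $K$ are comparable and both oscillate, which amplifies $w$ exponentially.

Three points need proof. First, the amplified wave must excite the next, larger rectangle. We reduce its quadratic effect there to a nonzero multiple of $\int|\na_yw|^2$, so its shape need not be known. Second, high frequencies must not be amplified. This follows from the conservation of wave action, and lets us end each rectangle when $w$ reaches a prescribed size. Third, the plane wave must be made singular along one ray only, which raises its regularity to $H^\sigma$. We do this by solving backwards in time, away from the support of $w$.

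Section \ref{S2} sets up the profiles and coordinates. Section \ref{S3} contains a weighted energy estimate, which is used in Section \ref{S4} to build the reference solutions. High frequencies are handled in Section \ref{S5}, and the bootstrap is closed in Section \ref{S6}. Section \ref{S7} proves the transfer between scales, and Section \ref{S8} proves Theorem \ref{thm}. The unstable mode is constructed in the Appendix.

The following conventions are used from now on.
\begin{itemize}
\item The Cartesian coordinates are $(x^0,x^1,y)$, and $t$ denotes a characteristic coordinate. The operators $\na,\De,\dv$ act in $y$.
\item $\chi$ is smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.
\item $k$ is a large absolute integer, $\de_1=(3-\sigma)/10$, and $\de_1\gg\de_2\gg\de_3\gg\ve>0$ are chosen in this order.
\item $X\lx Y$ means $X\le C_\iota D^{-\iota}Y$ for every $\iota>0$, where $D$ is the weight of Subsection \ref{S24}. At a fixed scale $\la_n$, $D$ is replaced by $\la_n$.
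\item Constants do not depend on $n$ or on the parameters $z_j$ and $M$ below, and $o(\cdot)$ refers to $n\to\infty$.
\end{itemize}

\section{Some preliminaries}\label{S2}

\subsection{Reduction near a simple wave}

Let $f(v)=v+v^{p+1}/(p+1)$, so that the equation reads $\p_0f(\p_0\phi)=\p_1^2\phi+\De\phi$. Let $b(t)$ be smooth and zero for $t\le0$, and put $c=f'(b)^{-1/2}$. Near the origin, define coordinates $(u,t)$ by
$$x^0=\int_0^tc^{-3/2}+c^{-1/2}u,\qquad x^1=\int_0^tc^{-1/2}-c^{1/2}u .$$
With $\theta=1-\f12c'u$, one has $\p_u=c^{-1/2}(\p_0-c\p_1)$ and $\p_t=c^{-3/2}\theta(\p_0+c\p_1)$. Hence $\p_0\phi_b=b$, $\p_1\phi_b=\int_0^b\sqrt{f'}$ define a smooth solution $\phi_b$ vanishing for $t\le0$. For $\phi=\phi_b+c^{1/2}U$, the equation multiplied by $c^{-1/2}\theta$ becomes
$$\cP[U]:=U_{ut}-\theta\De U+\tfrac12(\theta\p_u+c\p_t)\big(f(b+V)-f(b)-f'(b)V\big)=0,$$
where $V=\f c2U_u+\f{c^{3/2}}{2\theta}\p_t(c^{1/2}U)$. Thus
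\begin{equation}\label{KZ}
\cP[U]=U_{ut}+K'(t)U_uU_{uu}-\De U+\mathcal E[U],\qquad K'=\f{pb^{p-1}}{8(1+b^p)},\quad K(0)=0 .
\end{equation}
Give $u$ the weight $1$ and $\p_u^i\p_y^\be\p_t^jU$ the weight $2-i-|\be|/2$. The first three terms have weight $1$. The remainder $\mathcal E$ is a polynomial in these quantities with smooth coefficients, affine in the second derivatives, and its monomials have weight at least $2$. Since $p-1$ is odd, every $K'$ which vanishes for $t\le0$ and is the $(p-1)$-th power of a smooth function comes, near $t=0$, from a smooth $b$.

\subsection{An unstable mode}

\begin{lemma}\label{floq}
There are constants $a\in(0,\f12)$ and $\ga>0$, and a smooth $2\pi$-periodic function $B$, with the following properties.
\begin{itemize}
\item[(1)] $\f14\le B\le\f12$, $B=\f12$ near $0$, and $B'$ is the $(p-1)$-th power of a smooth periodic function.
\item[(2)] The equation $\ze_{z\tau}+\f14(1+aB(\tau)\cos z)\ze=0$ has a real solution $\ze^0=e^{-\ga(z+\tau)}P(z,\tau)$, where $P\in C^2$ is doubly periodic and positive on $[1,2]^2$.
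\item[(3)] With $\cK=1/B-1$ and $Ig(\tau)=\int_\tau^\infty Bg$,
$$\mathcal I:=\int_0^\infty B\,\big(2\cK I[\cK,I]-[\cK,I]I\cK\big)\ze^0(0,\cdot)\,d\tau\ne0 .$$
\end{itemize}
\end{lemma}
The proof is in the Appendix. These objects depend only on $p$.

\subsection{The two profiles}

For all large $n$, set
\begin{gather*}
L_n=(1+\de_3)^n,\qquad\la_n=e^{-L_n},\qquad s_n=\la_n/n,\qquad N_n=4\de_2L_n/\ga,\\
A_n=e^{-n^3},\qquad t_n=e^{-n^2},\qquad r_n=e^{-n}t_n .
\end{gather*}
Note that $r_{n-1}=e^nt_n$ and $L_n,A_n^{-1},r_n^{-1}\lx1$. The variables $(z,\tau)$ of level $n$ are defined by $s=\la_nz$ and $t=t_n\int_0^\tau B$.

Let $K=0$ for $t\le0$. On $[r_n/2,r_n]$, let $K$ increase from $A_{n+1}$ to $A_n$, with $K'$ the $(p-1)$-th power of a rescaled bump function. From $t=r_n$ to $\tau=2\pi\lceil N_n\rceil$, let $K=A_n\cK(\tau)$. From there to $t=r_{n-1}/2$, let $K=A_n$. Since $A_n$ is smaller than every power of $r_n$, the function $(K')^{1/(p-1)}$ is smooth. This fixes $b$.

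Given parameters $z_n\in[2,3N_n]$, define on $[s_n,s_{n-1}]$
$$A(s)=A_{n+1}^{\chi(nz)}\Big(A_n\big(1+a\chi(z-z_n+1)\cos z\big)\Big)^{1-\chi(nz)} .$$
Thus $A=A_n(1+a\cos z)$ for $2/n\le z\le z_n$, and $A=A_n$ for $z\ge z_n+1$. On $[s_n,s_{n-1}]$ one has $A_{n+1}\le A\le2A_n$ and
\begin{equation}\label{Aprop}
\la_n\f{A'}A\ge-C,\qquad\la_n\f{|A'|}A\le C\ \ (z\ge1),\qquad\int\f{|A'|}A\le CL_n,\qquad\f{s|A'|}A\le C\de_2|\log s| .
\end{equation}
For $s<0$, put $A=1/\big|\log|s|\big|$. Let $G_0''=A$ and $G_0(0)=G_0'(0)=0$.

\subsection{Characteristic coordinates and the perturbed equation}\label{S24}

We work near the origin of $(s,t,y)$-space in one of two settings.

{\bf Setting I.} Here $s>0$, $G=G_0$, $\hat d=0$ and $D=s$.

{\bf Setting II.} Let $d=|y|^{2/(1-2\de_1)}$, let $R$ be a large absolute constant, and put
$$\tilde A=A^{1-\chi(|s|/d)}|\log d|^{-\chi(|s|/d)},\qquad
G=G_0+\chi\Big(\f{-2s}{Rd}\Big)\int_{2d}^s(s-s')(\tilde A-A)\,ds' .$$
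Then $G$ is smooth for $(s,y)\ne0$ and equals $G_0$ outside $-Rd\le s\le2d$. We work in $s\le3d$, with $\hat d=d\,\chi(-s/(Rd))$ and $D=4\hat d-s\sim|s|+d$.

In both settings, put $m=G_{ss}+K$ and $\cL=\p_s\p_t-m\De$. For $\p^\al=\p_s^i\p_y^\be\p_t^j$, let
$$[\al]=i+\tfrac12|\be|,\qquad|w|_l=\sum_{|\al|\le l}D^{[\al]}|\p^\al w| ,$$
and write $g\in S^q$ if $|g|_l\lx D^q$ for all $l$. Then
\begin{equation}\label{Gprop}
G\in S^2,\quad m^{\pm1}\in S^0,\quad\na G\in S^{3/2+\de_1},\quad\na^2G\in S^{1+2\de_1},\quad|\na D|+|\na\hat d|\lesssim D^{1/2+\de_1},
\end{equation}
and in Setting II
\begin{equation}\label{mII}
0<G_{ss}\lesssim|\log D|^{-1},\qquad D|m_s|\le C\de_2\big(1+|\log D|\,\hat d/D\big)m .
\end{equation}
Indeed, $\tilde A-A$ is $O(1/|\log d|)$ and is supported in $|s|\le2d$. So $G_{ss}=\tilde A$ for $s\ge-Rd/2$, and $G_{ss}=A(1+O(1/R))$ for $s\le-Rd/2$. Wherever $G$ or $\hat d$ depends on $y$, a $y$-derivative costs $|y|^{-1}\sim D^{-1/2+\de_1}$, up to a factor $\lx1$. Finally, \eqref{mII} uses \eqref{Aprop} and $|\log A|=o(|\log|s||)$.

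Change variables by $u=G_s+Ks$, so that $u_s=m$, and let $\bar U=su-G-\f12Ks^2\in S^2$. In the variables $(u,t,y)$,
$$\bar U_u=s,\qquad\bar U_t=-\tfrac12K's^2,\qquad\na\bar U=-\na G .$$
Hence $\cP[\bar U]=\De G-|\na G_s|^2/m+\mathcal E[\bar U]$. This belongs to $S^2$ in Setting I and to $S^{1+2\de_1}$ in Setting II.

From now on, derivatives refer to $(s,t,y)$. Let $U$ satisfy $|U-\bar U|_{k+4}\lesssim D^{2.9}$, and consider
\begin{equation}\label{pert}
m\big(\cP[U+w]-\cP[U]\big)=F .
\end{equation}
The old derivatives $\p_u,\p_t,\na$ become $m^{-1}\p_s$, $\p_t-K'sm^{-1}\p_s$, $\na-m^{-1}\na G_s\,\p_s$. By \eqref{KZ} and \eqref{Gprop}, the left side of \eqref{pert} equals
$$\cL w-\sum_{|\al|\le2}h_\al D^{[\al]-1}\p^\al w .$$
Here $h_\al$ is a polynomial in the quantities $D^{[\be]-2}\p^\be w$, $|\be|\le1$. Its coefficients obey the bounds of $S^0$, and its constant term those of $S^{\de_1}$ (of $S^{0.9}$ in Setting I), up to order $k+2$. Suppose that
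\begin{equation}\label{small}
|w|_{k-1}\le D^{2+\de}\quad\text{for some }0<\de\le\de_1 .
\end{equation}
When \eqref{pert} is differentiated at most $k$ times, each product has at most one factor with more than $k-1$ derivatives of $w$. So, with $\cH=\sum_{|\be|=2}h_\be D^{[\be]-1}\p^\be$ and $\cF=D|F|_k$,
\begin{equation}\label{H}
|h_\be|_{k-2}\lx D^\de,\qquad D^{1+[\al]}\big|\p^\al\cL w-\cH\p^\al w\big|\lx D^\de|w|_{k+1}+\cF\quad(|\al|\le k).
\end{equation}
In Setting I we also have the more precise form
\begin{equation}\label{precise}
\cL w=F-\p_s\Big(\f{K'}{2m^2}w_s^2\Big)+O\big(s^{-1/5}|w|_2\big).
\end{equation}

\section{Weighted energy estimates}\label{S3}

In this section $t$ may be translated. In Setting II we also reverse the signs of both $s$ and $t$. This preserves the form of $\cL$, and gives in both settings
$$\tfrac12\le D_s\le1,\qquad\hat d_s\le0,\qquad0\le\hat d\le D .$$
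Put $\vt(D)=1/|\log D|$ and
$$\cD_T=\{t+\vt(D)\le T\},\qquad\Sigma_T=\{t+\vt(D)=T\},\qquad
\|g\|_T^2=\sup_{T'\le T}\int_{\Sigma_{T'}}g^2\,\f{ds\,dy}D .$$
Sobolev's inequality on boxes of size $D\times D^{1/2}\times D^{1/2}$ gives
\begin{equation}\label{sob}
|w|_{k-1}\lesssim D^{q-1/2}\big\|D^{-q}|w|_{k+1}\big\|_T\quad\text{in }\cD_T .
\end{equation}
In Setting I we also allow the {\it planar case}, where $w$ does not depend on $y$. Then $dy$ and the factor $D^{-1/2}$ in \eqref{sob} are omitted.

Under \eqref{small}, the principal symbol of \eqref{pert} at $d\varphi$ is $\varphi_s\varphi_t-m|\na\varphi|^2$, with an error $\lx D^{\de-1}(D|\varphi_s|+|\varphi_t|+D^{1/2}|\na\varphi|)^2$. So for small $D$ the level sets of $t+\vt$, $t+\f12\vt$ and $t+\log D$ are spacelike. We always solve \eqref{pert} with $w=0$ in the past and with $F$ supported in $t\ge0$, away from $D=0$. Then $w$ is supported in $t+\f12\vt\ge0$, away from $D=0$. In particular $D\le e^{-1/(2T)}$ on its support in $\cD_T$. By the classical local theory \cite{Ma}, $w$ can be continued in $T$ as long as \eqref{small} holds.

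\begin{lemma}\label{EE}
Let $w$ have compact support in $\cD_T\cap\{D>0,\ t+\f12\vt\ge0\}$ and satisfy \eqref{H} for some $\cF\ge0$. Let $0<e\le\de/10$ and $2e\le q\le3$. Except in the planar case, assume that
\begin{equation}\label{mcond}
D|m_s|\le c_ke\big(1+|\log D|\,\hat d/D\big)m\quad\text{wherever }\cF<|w|_{k+1},
\end{equation}
where $c_k>0$ is a small constant. Then, for small $T$,
$$\big\|D^{e-q}|w|_{k+1}\big\|_T\le\|D^{-q}\cF\|_T .$$
In Setting I, the hypotheses and both norms may be restricted to a region $\log s+t\le{\rm const}$.
\end{lemma}

\begin{proof}
In the planar case $\cL=\p_s\p_t$, and we replace $m$ by $1$.

{\bf Step 1. Commutation.} Let $w_\al=\p_s^i\p_y^\be(m^{-1}\p_t)^jw$, and apply the same operator to $m^{-1}\cL w=m^{-1}\p_t\p_sw-\De w$. A commutator with $m^{-1}\p_t$ replaces one $\p_s$ by $m_s/m$, or one $\p_y$ by $m_y/m$. The latter gains $D^{\de_1}$. So for $W=w_\al$ with $|\al|\le k$,
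\begin{equation}\label{comm}
\cL W=C_\al\f{m_s}mW_t+\cH W+\mathcal R,\qquad D^{1+[\al]}|\mathcal R|\lx|w|_{|\al|}+D^\de|w|_{k+1}+\cF .
\end{equation}
The term $|w|_{|\al|}$ is absent if $\al=0$.

{\bf Step 2. Weights.} List the indices with $1\le|\al|\le k+1$ by increasing $|\al|$ and, for equal $|\al|$, by increasing $[\al]$. Insert $\al=0$ after the indices of length one. Let $\ell(\al)\in\{1,\dots,\bar\ell\}$ be the position of $\al$, let $e'=e/(4\bar\ell)$, and set
$$\om_\al=\exp(-\Phi)\,D^{2[\al]+2\ell(\al)e'-2q-1},\qquad\Phi=\tfrac e2|\log D|\,(1-\hat d/D).$$
Then $D^{e/2}\le\exp(-\Phi)\le1$ and $|\na\om_\al|\lx D^{\de_1-1/2}\om_\al$. Call a term {\it negligible} if it is
$$\lx D^{e'}\Big(\sum_{|\be|\le k+1}\om_\be w_\be^2+D^{-2q-1}\cF^2\Big).$$

{\bf Step 3. Multipliers.} For $\om=\om(s,y)$ we have
\begin{align}
\p_s\Big(\f\om mW_t^2\Big)+\p_t(\om|\na W|^2)-2\dv(\om W_t\na W)&=\Big(\f\om m\Big)_sW_t^2-2W_t\na W\!\cdot\!\na\om+\f{2\om}mW_t\cL W,\label{ida}\\
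\p_t(\om W_s^2)+\p_s(\om m|\na W|^2)-2\dv(\om mW_s\na W)&=(\om m)_s|\na W|^2-2W_s\na W\!\cdot\!\na(\om m)+2\om W_s\cL W.\label{idb}
\end{align}
For each $\al\ne0$ we integrate one of these over $\cD_{T'}$, choosing $W$ and $\om$ as below. The terms containing $\na\om$, $\na m$ or $\na D$ gain $D^{\de_1}$. The term containing $\cH W$ is integrated by parts in the usual way, which leaves bulk and boundary terms quadratic in $\p W$ with a gain $D^\de$. All these are negligible, because $e\le\de/10$.

If $[\al]=0$, write $w_\al=m^{-1}W_t$ and use \eqref{ida} with $\om=D^{1-e'/2}\om_\al$. The flux through $\Sigma_{T'}$ controls $\om_\al w_\al^2$, since $D\vt'm\gtrapprox1$. As $q\ge2e$,
$$-D\p_s\log\om\ge\tfrac e4\big(1+|\log D|\,\hat d/D\big).$$
By \eqref{mcond}, half of this absorbs the terms with $m_s$, except where $\cF\ge|w|_{k+1}$, and there they are negligible. The other half reduces $\om W_t\mathcal R/m$ to a multiple of $\om D\mathcal R^2/m$, which is negligible.

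If $w_\al=\p_{y_i}W$, use \eqref{ida} with $\om=\om_\al$. The remaining terms are $\lx\om(D^{-1}W_t^2+D\mathcal R^2)$. They are negligible because $W_t$ comes earlier in the list than $w_\al$.

Otherwise write $w_\al=W_s$ and use \eqref{idb} with $\om=\om_\al$. Apart from $\om W_s^2$, the remaining terms are $\lx\om(D^{-1}|\na W|^2+D^{-2}W_t^2+\mathcal R^2)$. They are negligible for the same reason.

Finally, $w$ itself is estimated by integrating $w_t$ in $t$. Thus $\mathcal N=\sup_{T'\le T}\sum_\al\int_{\Sigma_{T'}}\om_\al w_\al^2\,ds\,dy$ satisfies $\mathcal N\le c(T)(\mathcal N+\|D^{-q}\cF\|_T^2)$, where $c(T)\to0$ as $T\to0$. This proves the estimate. A boundary $\log s+t={\rm const}$ carries fluxes with the same positivity, and we include its integral in $\mathcal N$.
\end{proof}

\section{The reference solutions}\label{S4}

\begin{proposition}\label{planar}
There is $T_0>0$ such that, for all parameters $z_n$ and all large $M$, there is a smooth planar function $U^M$ on $\cD_{T_0/2}$ (Setting I) with
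$$|U^M-\bar U|_{2k}\le s^{2.9},\qquad\cP[U^M]=0\quad\text{for }s\ge2\la_{M+1},\ t\ge-T_0/4 .$$
If $A$ is changed only for $s\ge z\la_n$, where $2\le z\le3N_n$ and $n$ is large, then $U^M$ is unchanged for $s\le(z-1)\la_n$.
\end{proposition}

\begin{proof}
Solve \eqref{pert} with $U=\bar U$ and $F=-m\cP[\bar U](1-\chi(s/\la_{M+1}))\chi(-4t/T_0)$, after translating $t$ by $T_0/2$. Since $T_0^{-1}\lesssim|\log s|$ on the support, $\cF\lx s^3$. Lemma \ref{EE}, with $2k+1$ in place of $k$, $\de=\de_1$ and $q=2.99$, gives $|w|_{2k}\le s^{2.9}$. This improves \eqref{small}, and we put $U^M=\bar U+w$. Now $h_\al\lx s^{0.9}$, so the level sets of $\log s+\la_n^{1/2}t$ are spacelike for $s\le4N_n\la_n$. The last assertion follows by local uniqueness.
\end{proof}

\begin{proposition}\label{local}
Let $U^\infty$ be a planar solution of $\cP=0$ for small $s>0$ and small $|t|$, with $|U^\infty-\bar U|_{2k-1}\le s^{2.9}$ in Setting I. Then, in the coordinates of Setting II, there is a solution $U^{(0)}$ on a neighborhood of the origin with the line $\{s=0,\ y=0\}$ removed, such that
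$$U^{(0)}=U^\infty\quad\text{for }s\ge3d,\qquad|U^{(0)}-\bar U|_{k-2}\lesssim D^{2+\de_1/2}\quad\text{for }s\le3d .$$
\end{proposition}

\begin{proof}
Let $v$ be the difference $U^\infty-\bar U$ of Setting I, and put $U=\bar U+(1-\chi(s/d))v$ in Setting II. Then $U=U^\infty$ for $s\ge2d$, and $|\cP[U]|_k\lx D^{1+2\de_1}$ elsewhere.

Replace $(s,t)$ by $(-s,T/2-t)$. Solve \eqref{pert} with $F=-m\cP[U](1-\chi(8t/T))(1-\chi(D/D_0))$, where $D_0>0$. In the new variables the surface $s+(\f52+t)d=0$ is spacelike, because $|\na d|^2\ll d$. So $w$ vanishes near the boundary of Setting II.

We have $\cF\lx D^{2+2\de_1}$, and the set $\{D\sim2^{-j}\}$ has measure $\lesssim2^{-j(1-2\de_1)}$ for $ds\,dy/D$. Thus $\|D^{-q}\cF\|_T\le1$ for $q=\f52+0.9\de_1$ and small $T$. Take $\de=\de_1/2$ and $e=\de_1/20$. Condition \eqref{mcond} follows from \eqref{mII} and $\de_2\ll\de_1$. Lemma \ref{EE} and \eqref{sob} give $|w|_{k-1}\lesssim D^{2+0.85\de_1}$, which improves \eqref{small} uniformly in $D_0$.

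Let $D_0\to0$ along a subsequence and put $U^{(0)}=U+w$. In the original variables, it solves the equation for $\vt(D)-T/2\le t\le T/4$.
\end{proof}

\section{Top order $L^2$ estimates on one scale}\label{S5}

Sections \ref{S5}--\ref{S7} use Setting I. Where $A$ and $K$ both oscillate, a direct energy estimate loses a power of $\la_n$. The next lemma avoids this loss at the price of a lower order term.

\begin{lemma}\label{top}
Let $T\le\vt(4N_n\la_n)$. Let $w$ satisfy \eqref{H} and have compact support in $\cD_T\cap\{t\ge0,\ s\ge s_n/4\}$. Then, for large $n$,
$$\big\||w|_{k+1}\big\|_T\lx\|w\|_T+\|\cF\|_T .$$
\end{lemma}

\begin{proof}
Use the coordinates $\mathsf t=\vt(s)+t$, $\mathsf x=\vt(s)-t$ and $y/\la_n^{1/2}$. Then
$$\cL=\vt'(s)\,\Box,\qquad\Box=\p_{\mathsf t}^2-\p_{\mathsf x}^2-\mathsf m\De,\qquad\mathsf m=m/(\la_n\vt').$$
We extend the coefficients from the support of $w$ so that $\mathsf m$ remains independent of $y$, and $\mathsf m^{\pm1}$ and their derivatives are $\lx1$. The coefficients of $\cH'=\cH/\vt'$ are $\lx\la_n^\de$ in $C^{k-2}$.

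We claim that if $(\Box-\cH')W=g$ and $W$ vanishes in the past, then
\begin{equation}\label{action}
\mathsf M:=\sup_{\mathsf t\le T}\|\p W\|_{L^2}\lx\mathsf M_0:=\sup_{\mathsf t\le T}\big(\|W\|_{L^2}+\|g\|_{L^2}\big).
\end{equation}
After a division we may assume that $\cH'$ does not contain $\p_{\mathsf t}^2$. The equation bounds $W_{\mathsf{tt}}$ in $H^{-1}$, so interpolation in $\mathsf t$ gives $\|W_{\mathsf t}\|_{H^{-1}}^2\lx\mathsf M_0(\mathsf M+\mathsf M_0)$.

Let $(\xi,\eta)$ be dual to $(\mathsf x,y)$, let $\nu=(1+\sup|\mathsf m_{\mathsf t}|)^{-1}$, and define
$$\Omega=(1+\xi^2+\mathsf m|\eta|^2)^{1/2},\qquad\Theta=(\nu^2\Omega^2+|\eta|^2)^{1/2},\qquad\mathsf q=(\Theta/\Omega)^{1/2}\ge\nu^{1/2}.$$
The symbol $\mathsf q$ has order zero and seminorms $\lx1$. Put $\mathsf Q=\Op(\mathsf q)$, $\mathsf H=\Op(\Omega^2)$ and
$$\mathsf E=\|\mathsf QW_{\mathsf t}\|^2+\langle\mathsf H\mathsf QW,\mathsf QW\rangle-\operatorname{Re}\langle\Op((\mathsf q^2)_{\mathsf t})W,W_{\mathsf t}\rangle .$$
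Since $\mathsf q$ is a function of $\Omega$ and $\eta$, and $\mathsf m$ does not depend on $y$, the bracket $\{\Omega^2,\mathsf q\}$ vanishes. So $[\mathsf H,\mathsf Q]$ has order zero. In $d\mathsf E/d\mathsf t$, the principal terms quadratic in $W_{\mathsf t}$ cancel. Those quadratic in $W$ have the symbol
$$(\mathsf q^2\Omega^2)_{\mathsf t}+(\mathsf q^2)_{\mathsf t}\Omega^2=2\Omega\Theta_{\mathsf t}=\nu^2\mathsf m_{\mathsf t}|\eta|^2\Omega/\Theta\le\mathsf q^2\Omega^2 .$$
In the terms containing $\cH'$, we commute $\mathsf Q$ with the coefficients and integrate by parts. After integration in $\mathsf t$ they contribute $\lx\la_n^\de(\mathsf M+\mathsf M_0)^2$. The sharp G\aa rding inequality now gives $\mathsf E(\mathsf t)\le\int_0^{\mathsf t}\mathsf E+\mathsf R$ and $\mathsf E\ge c_n\|\p W\|^2-\mathsf R$, where
$$c_n^{-1}\lx1,\qquad\mathsf R\lx\la_n^\de\mathsf M^2+\mathsf M^{3/2}\mathsf M_0^{1/2}+\mathsf M_0^2 .$$
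Gronwall's and Young's inequalities yield \eqref{action}.

Apply \eqref{action} to $W=\p^\al w$, $|\al|\le k$. In $[\p^\al,\mathsf m]\De w$, each term of order $|\al|+1$ is a $y$-derivative of some $\p^{\al'}w$, where $|\al'|=|\al|$ and $\al'$ has fewer $(\mathsf t,\mathsf x)$-derivatives than $\al$. We use induction on $|\al|$ and then on the number of these derivatives. This gives $\||w|_{k+1}\|_T\lx\|w\|_T+\|\cF\|_T+\la_n^\de\||w|_{k+1}\|_T$, and the last term is absorbed.
\end{proof}

\section{Bootstrap assumptions and a priori estimates}\label{S6}

Fix a large $n_0$, let $M>n_0$, and put
$$\ka=\tfrac52+\de_2,\qquad\eta_n=(4\la_nA_nt_n)^{-1/2},\qquad T_1=\vt(s_{n_0-1}/4).$$
Let $w$ solve \eqref{pert} with $U=U^M$ and, in the variables of level $M$,
\begin{equation}\label{seed}
F=\la_M^{1+3\de_2/2}F_0(z,\tau)\,\chi(4|y|^2/\la_M)\sin(\eta_My_1),
\end{equation}
where $F_0\in C_0^\infty((1,2)^2)$ is nonnegative and nonzero. This source disappears as $M\to\infty$. On $\cD_T$, $T\le T_1$, we make the bootstrap assumption
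\begin{equation}\label{BA}
|w|_{k-1}\le s^{2+\de_2-10\ve}.
\end{equation}
Then \eqref{H} holds with $\de=\de_2/2$. The wave speed of \eqref{main} is at most $1$, so $w$ is supported in the Minkowski future of the source, and in particular in $t\ge0$. The surface $|y|^2=s(1+8t)$ is spacelike. Together with \eqref{precise}, this gives
\begin{equation}\label{supp}
\operatorname{supp}w\subset\{t\ge0,\ s\ge\la_M/2,\ |y|^2\le2s\},\qquad|\cL w|\lesssim s^{1+3\de_2/2}.
\end{equation}
Taking $\om=1$ in \eqref{ida}, we obtain
\begin{equation}\label{cons}
\p_s(w_t^2/m)+\p_t|\na w|^2-2\dv(w_t\na w)=-A'm^{-2}w_t^2+2w_t\cL w/m .
\end{equation}
The integral of $|w_t\cL w|/m$ over $s\le\bar s$ is at most $\bar s^{\,2\ka+\de_2/3}$. Define
$$Q_n(z)=\{s_n\le s\le z\la_n,\ 0\le t\le r_{n-1}\},\qquad E_n(z)=-\int_{Q_n(z)\cap\cD_T}A'm^{-2}w_t^2\,ds\,dt\,dy,$$
and $Q_n=Q_n(z_n+1)$. Since $r_{n-1}\ll L_n^{-3}$,
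\begin{equation}\label{rect}
Q_n(z)\subset\cD_{\vt((z+1)\la_n)}\qquad(z\le4N_n).
\end{equation}
The parameters $z_n$ will be chosen so that, for all $n\ge n_0$,
\begin{equation}\label{stop}
E_n(z)\le\la_n^{2\ka}\quad\text{whenever }z\le z_n-2\text{ and }Q_n(z)\subset\cD_T .
\end{equation}

\begin{proposition}\label{apriori}
Assume \eqref{BA} and \eqref{stop}. Then the following hold for $n\ge n_0$.
\begin{itemize}
\item[(1)] The integral of $|A'|m^{-2}w_t^2$ over $\cD_T\cap\{s\le s_{n-1}\}$ is $\lesssim L_n\la_n^{2\ka}$. The part outside $Q_n$ is $o(\la_n^{2\ka})$.
\item[(2)] If $Q_n\subset\cD_T$ and $E_n(z_n-2)=\la_n^{2\ka}$, then $E_n(z_n+1)\sim\la_n^{2\ka}$.
\item[(3)] The norm $\||w|_{k+1}\|_T$ restricted to $\log s+t\le\log s_{n-1}$, denoted by $Y_n$, is at most $\la_n^{\ka-4\ve}$.
\end{itemize}
Moreover, \eqref{BA} improves. Hence $w$ exists and satisfies \eqref{BA} as long as $T\le T_1$ and \eqref{stop} holds.
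\end{proposition}

\begin{proof}
We use downward induction on $n$. For $n>M$ there is nothing to prove.

{\bf Part 1. Proof of (1) and (2).} Let $J(s)=\int w_t^2/m\,dt\,dy$, integrated over the section of $\cD_T$ at $s$, and let $\bar J=\sup_{s\le4N_n\la_n}J(s)$. For $t\ge r_{n-1}$ we have $m\ge A_{n-1}$. So by \eqref{Aprop}, the part of the integral in (1) with $s\ge s_n$ and $t\ge r_{n-1}$ is $\lesssim L_nA_nA_{n-1}^{-1}\bar J$. The part with $s\le s_n$ is $o(\la_n^{2\ka})$ by induction.

Integrate \eqref{cons} over the part of $\cD_T$ with $s\le z\la_n$, and drop the nonnegative flux through $\Sigma_T$. With \eqref{Aprop}, this gives for $z\le4N_n$
$$J(z\la_n)\le E_n(z)+e_n,\qquad E_n'(z)\le C(E_n(z)+e_n),\qquad e_n=o(\la_n^{2\ka}+\bar J),$$
where $E_n=0$ for $z\le1/n$. Let $z'$ be the largest $z$ to which \eqref{stop} applies, or $1/n$ if there is none. By \eqref{rect} and the definition of $A$, $E_n$ is constant for $z\ge z'+3$. Hence $E_n\lesssim\la_n^{2\ka}+e_n$, and so $\bar J\lesssim\la_n^{2\ka}$. Now (1) follows from \eqref{Aprop}.

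For $z\le2$ we have $E_n(z)\lesssim e_n=o(\la_n^{2\ka})$, so $z_n-2>2$ in (2). On $[z_n-2,z_n+1]$ we then have $|E_n'|\le C(E_n+e_n)$, which proves (2).

{\bf Part 2. Proof of (3).} The function $\tilde w=(1-\chi(4s/s_n))w$ satisfies \eqref{H} with $\cF=s|F|_k+1_{\{s\le s_n/2\}}|w|_{k+1}$. By Lemma \ref{top}, for $T'\le\min(T,\vt(4N_n\la_n))$,
\begin{equation}\label{wt}
\big\||\tilde w|_{k+1}\big\|_{T'}\lx\|\tilde w\|_{T'}+Y_{n+1}+\la_M^\ka .
\end{equation}
Integration in $t$ gives $\|\tilde w\|_{T'}^2\lx\bar J$. Also $Y_{n+1}\le\la_n^\ka$, since $\ve\ll\de_3$. Thus $X_n:=\|1_{Q_n}|w|_{k+1}\|_T\le\la_n^{\ka-\ve}$.

On $[s_j,s_{j-1}]$, for $t\ge0$ and outside $Q_j$, we have $s|m_s|/m\lesssim L_jA_j/A_{j-1}$. So Lemma \ref{EE} applies on $\log s+t\le\log s_{n-1}$, with $e=\ve$, $q=2\ve$ and $\cF=s|F|_k+\sum_{j\ge n}1_{Q_j}|w|_{k+1}$. It gives
$$Y_n\le\la_M^{\ka-3\ve}+\sum_{j\ge n}s_j^{-2\ve}X_j\le\la_n^{\ka-4\ve}.$$

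Finally, for $s_n/4\le s\le s_{n-1}/4$, Sobolev's inequality gives $|w|_{k-1}\le Cs^{-1/2}Y_n\le s^{2+\de_2-5\ve}$. This improves \eqref{BA}.
\end{proof}

\section{Transfer to the next scale}\label{S7}

\begin{proposition}\label{transfer}
Let $n_0\le n\le M$ and $z_n=3N_n$. Suppose that, for each $n<j\le M$, $z_j-2$ is the first point at which $E_j=\la_j^{2\ka}$. Then $w$ exists on some $\cD_T$ containing a rectangle $Q_n(z)$ with $z\le2N_n+1$ and $E_n(z)=\la_n^{2\ka}$.
\end{proposition}

\begin{proof}
Write $\la=\la_n$, $\eta=\eta_n$, $N=N_n$ and $\rho=\la_{n+1}/\la_n=\la^{\de_3}$. Suppose that the conclusion fails. Then Proposition \ref{apriori} applies up to $T=\vt((2N+1)\la)$, and $\cD_T$ contains the region $0<z\le2N$, $0\le t\le r_{n-1}$.

{\bf Step 1. A solution of the adjoint equation.} For $0<z,\tau\le2N$, let $\mathcal V=Bm/(4A_n)$. Extend it to the quadrant by continuing the periodic formulas for $A$ and $K$. The same extension is understood in the integrals $\int_t^\infty$ below. Then $\mathcal V$ is bounded, and it equals $\mathcal V^0=\f14(1+aB\cos z)$ outside the thin set $\{\min(z,\tau)\le2/n\}$. Consider
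$$\tilde\ze=-\int_z^\infty\!\!\int_\tau^\infty\big(\mathcal V\tilde\ze+(\mathcal V-\mathcal V^0)\ze^0\big)$$
for functions supported in the thin set, with the norm $\sup e^{\ga(z+\tau)}|\tilde\ze|$. Both the operator and the source have norm $O(1/n)$. So $\hat\ze=\ze^0+\tilde\ze$ satisfies
\begin{equation}\label{zeta}
|\hat\ze-\ze^0|\lesssim n^{-1}e^{-\ga(z+\tau)},\qquad\hat\ze_z=\int_\tau^\infty\mathcal V\hat\ze,\qquad\hat\ze_\tau=\int_z^\infty\mathcal V\hat\ze .
\end{equation}
If $\De Y=-\eta^2Y$, then $\ze=\hat\ze\,Y(y)$ solves $\cL\ze=0$.

{\bf Step 2. Integral identities.} In this step and in Step 4, space-time integrals carry the factor $\chi(z/N)\chi(\tau/N)$, and $\equiv$ denotes equality up to $O(\la^{3+7\de_2/3})$. By \eqref{BA} and \eqref{supp}, terms in which this factor is differentiated are $\equiv0$, since $e^{-\ga N}=\la^{4\de_2}$. Testing \eqref{precise} with $\ze$ gives
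\begin{equation}\label{S}
S:=\int K'm^{-2}w_s^2\,\ze_s\equiv-2\int F\ze .
\end{equation}
If $n=M$, take $Y=\sin\eta y_1$. Then $\int F\ze\gtrapprox\la^{3+3\de_2/2}$, whereas $|S|\lx\la^{3+2\de_2-20\ve}$. This is a contradiction.

Let now $n<M$, and take $Y=\f12(\cos\eta y_1+\cos\eta y_2)$. Since $F$ is odd in $y_1$, \eqref{S} gives $S\equiv0$. Define
$$\Gamma=\eta^2\int_t^\infty\big(K(t)-K(t')\big)\ze(s,t',y)\,dt',\qquad\Pi=\int_t^\infty\Gamma\,dt' .$$
Since $\ze_s=\eta^2\int_t^\infty m\ze$, we have $\Gamma=-\ze_s+m\eta^2\int_t^\infty\ze$, and hence $\p_t(\Gamma/m)=K'm^{-2}\ze_s$. Multiply $\cL w$ first by $2\Gamma w_s/m$, and then by $2\na\Pi\cdot\na w+w\De\Pi$. Both integrals are $\lx\la^{3+5\de_2/2-10\ve}$ by \eqref{supp}. Integration by parts gives, respectively,
\begin{align*}
S&\equiv\int-\Gamma_s|\na w|^2+2w_s\na w\cdot\na\Gamma,\\
\int w_s\na w\cdot\na\Gamma&\equiv\int-2m\na^2\Pi(\na w,\na w)+w_t\na w\cdot\na\Pi_s-\tfrac12w^2\cL\De\Pi .
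\end{align*}
Therefore
\begin{equation}\label{key}
\int-\Gamma_s|\na w|^2-4m\na^2\Pi(\na w,\na w)+2w_t\na w\cdot\na\Pi_s-w^2\cL\De\Pi\equiv0 .
\end{equation}
No derivative of $A$ occurs here. By \eqref{zeta},
\begin{equation}\label{ker}
|\Gamma_s|+m|\na^2\Pi|\lesssim\la^{-2}e^{-\ga(z+\tau)},\qquad
\la^{1/2}|\na\Pi_s|+\la|\cL\De\Pi|\lx\la^{-2}e^{-\ga(z+\tau)}.
\end{equation}

{\bf Step 3. Concentration near $s=0$.} Let $|w|_*=|w|+|w_t|+s^{1/2}|\na w|$. We claim that
\begin{equation}\label{conc}
\int_{\f12\rho^{1/2}\le z\le2N,\ t\le r_{n-1}}e^{-\ga z}|w|_*^2\,\f{ds\,dt\,dy}s\le\rho^{1/5}\la_{n+1}^{2\ka}.
\end{equation}
Put $Z=7|\log\rho|/\ga<N$. By \eqref{BA}, the region $z\ge Z-1$ contributes $\lx\rho^7\la^{2\ka-20\ve}$. This is acceptable, since $2\ka<6$.

Let $\Lambda=\la^{-1/2}\rho^{-3/8}$, and let $w^\flat$ be the part of $w$ with $y$-frequencies at most $\Lambda$. Let $g(s)$ be the $L^2_{t,y}$ norm of $w^\flat_t$ on the section of $\cD_T$ at $s$. The projection commutes with $\cL$, so \eqref{supp} gives
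$$g(s)\le\Lambda^2\int_0^sg+Cs^{\ka+\de_2/2}.$$
Thus $g\lesssim\la^{\ka+\de_2/2}$ for $s\le\Lambda^{-2}=\rho^{-1/4}\la_{n+1}$. Beyond this point $\la A'/A\ge-C$, and \eqref{cons} for $w^\flat$ gives $g\lx e^{Cz}\la^{\ka+\de_2/2}$. Since $\de_3\ll\de_2$,
\begin{equation}\label{low}
g(s)\le\rho\la_{n+1}^\ka\qquad(z\le Z).
\end{equation}
Now use \eqref{wt} with $T'=\vt(Z\la)$. The frequencies above $\Lambda$ contribute $\lx\rho^{3/8}\||\tilde w|_1\|_{T'}$ to $\|\tilde w\|_{T'}$, and this is absorbed on the left. By \eqref{low} and Proposition \ref{apriori}(3), we obtain $\||w|_{k+1}\|_{T'}\lx\la_{n+1}^{\ka-4\ve}$.

For $z\ge\f12\rho^{1/2}$ we have $(\Lambda^2s)^{-1}\le2\rho^{1/4}$. So on $z\le Z-1$, the function $w-w^\flat$ contributes $\lx\rho^{1/4}\la_{n+1}^{2\ka-8\ve}$ to \eqref{conc}. By \eqref{low}, $w^\flat$ contributes $\lx\rho^{5/4}\la_{n+1}^{2\ka}$. This proves \eqref{conc}.

{\bf Step 4. The leading term.} By \eqref{conc}, there is $s_*\in[\f12\rho^{1/2}\la,\rho^{1/2}\la]$ at which $\int_{t\le r_{n-1}}w_t^2/m\,dt\,dy=o(\la_{n+1}^{2\ka})$. Let
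$$H(t)=\int_{s\le s_*}|\na w|^2\,ds\,dy,\qquad E=E_{n+1}(z_{n+1}+1).$$
Integrate \eqref{cons} over $s\le s_*$ up to time $t$, and use Proposition \ref{apriori}(1),(2) at level $n+1$. We find $E\sim\la_{n+1}^{2\ka}$ and
\begin{equation}\label{Ht}
H(t)=(1+o(1))E\quad(r_n\le t\le r_{n-1}),\qquad H(t)\lesssim L_nE\quad(t\le r_n).
\end{equation}
By \eqref{ker}, each of the following parts of \eqref{key} is $o(t_n\la^{-2}E)$:
\begin{itemize}
\item the region $s\ge s_*$, by \eqref{conc};
\item the last two terms on $s\le s_*$, which are $\lx\la^{-2}\rho^{1/4}Y_{n+1}^2$;
\item the first two terms on $s\le s_*$, $t\le r_n$, by \eqref{Ht} and $L_nr_n=o(t_n)$.
\end{itemize}
On the rest of the support, $m=A_n(\cK+o(1))$ and $\eta|y|=o(1)$. So $Y=1+o(1)$ and $\na^2Y=-\f12\eta^2({\rm Id}+o(1))$. Recall that $dt=t_nB\,d\tau$ and $\eta^2A_nt_n=1/(4\la)$. Then \eqref{zeta} gives, with $\ze^0=\ze^0(0,\cdot)$ and up to errors $o(1)\la^{-2}e^{-\ga\tau}$,
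$$\Gamma_s=\f{[\cK,I]I\cK\ze^0}{16\la^2},\qquad-4m\na^2\Pi=\f{2\cK I[\cK,I]\ze^0}{16\la^2}\,{\rm Id}.$$
By \eqref{Ht}, the left side of \eqref{key} equals
$$\f{t_n}{16\la^2}\big(\mathcal I+o(1)\big)E .$$
Since $\mathcal I\ne0$, its modulus is $\gtrapprox\la^{3+2\de_2}\rho^6$. As $\de_3\ll\de_2$, this contradicts \eqref{key}.
\end{proof}

\section{Non-uniqueness}\label{S8}

\subsection{Two solutions near the origin}

Fix $M$, and start with $z_n=3N_n$ for all $n$. For $n=M,M-1,\dots,n_0$ in turn, let $z_n^*$ be the first point at which $E_n=\la_n^{2\ka}$, given by Proposition \ref{transfer}, and reset $z_n=z_n^*+2$. By Proposition \ref{planar} and \eqref{rect}, this does not change $w$ on $Q_n(z_n^*)$ or on the earlier rectangles. So \eqref{stop} holds at level $n$ from then on. We obtain $w^M$ on $\cD_{T_1}$ satisfying \eqref{BA}, \eqref{supp} and
\begin{equation}\label{hit}
E_n(z_n-2)=\la_n^{2\ka}\qquad(n_0\le n\le M).
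\end{equation}

Let $M\to\infty$ along a subsequence for which every $z_n$ converges, $U^M\to U^\infty$ in $C^{2k-1}_{\rm loc}$, and $w^M\to w$ in $C^{k-2}_{\rm loc}$, on $s>0$. The sources \eqref{seed} leave every compact subset of $s>0$. Hence $U^\infty$ and $U^\infty+w$ both solve $\cP=0$. The identity \eqref{hit} persists for every $n\ge n_0$, so $w$ does not vanish identically in any neighborhood of the origin. The supports of the sources shrink to the origin, so $w$ is supported in the cone $|x|\le x^0$.

Let $U^{(0)}$ be given by Proposition \ref{local}. On the support of $w$ we have $|y|^2\le2s$, and hence $s>3d$. There the two coordinate systems coincide and $U^{(0)}=U^\infty$. So $U^{(1)}=U^{(0)}+w$ is a solution as well. Since $u=G_s+Ks$ is continuous and strictly increasing in $s$, the functions
$$\phi^{(i)}=\phi_b+c^{1/2}U^{(i)},\qquad i=0,1,$$
solve the equation in a neighborhood of the origin, away from the ray $\{u=0,\ y=0\}$. They have the same data on $x^0=0$.

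\subsection{Regularity and proof of Theorem \ref{thm}}

Write now $D=|s|+d$. We have $|U^{(i)}|_3\lx D^2$. Each Cartesian derivative costs a factor $\lx D^{-1}$, so
\begin{equation}\label{cart}
|\p^j(\phi^{(i)}-\phi_b)|\lx D^{2-j}\qquad(0\le j\le3).
\end{equation}
Thus $\phi^{(i)}$ extends as a $C^1$ function across the ray. Since $|u|\lesssim D$, its second derivatives lie in $L^q_{\rm loc}$ for all $q<\infty$. Hence $\p\phi^{(i)}\in C^\al$ for all $\al<1$.

As $D\to0$ near a point with $t>0$, we have $\bar U_{uu}=1/m\to1/K(t)$. The other second derivatives of $\bar U$ in $(u,t,y)$, and all those of $U^{(i)}-\bar U$, tend to zero. So $\phi^{(i)}$ is a $C^2$ solution in $x^0\ge0$, except at the origin.

Decompose $\phi^{(i)}-\phi_b$ by a smooth dyadic partition of unity into pieces with $D\sim2^{-l}$. On each slice $x^0={\rm const}$, the $l$-th piece is supported in $|u|\lesssim2^{-l}$, $|y|\lesssim2^{-l(1/2-\de_1)}$. By \eqref{cart}, its derivatives of order $j\le3$ have $L^2$ norm $\lx2^{-l(3-\de_1-j)}$. Since $\sigma<3-\de_1$, interpolation shows that the series converges locally in $C_{x^0}H^\sigma\cap C^1_{x^0}H^{\sigma-1}$.

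Finally, for small $r>0$, put
$$(\phi_0,\phi_1)=\chi(|x|/r)\,(\phi^{(0)},\p_0\phi^{(0)})|_{x^0=0}.$$
We have $D\lx|u|+|y|$: if $|y|\le D^{1/2}$, then $G=G_0$ and $|u|\gtrapprox|s|\sim D$. So only pieces with $2^{-l}\lx r$ meet the support of the cutoff, and the cutoff preserves their bounds. Also, $\phi_b$ vanishes to infinite order at the origin. Hence the $H^\sigma\times H^{\sigma-1}$ norm of the data tends to zero with $r$.

The data $(1-\chi(8|x|/r))(\phi_0,\phi_1)$ belong to $H^5\times H^4$, so they have a local $C^2$ solution \cite{Ma}. For a short time it agrees with both $\phi^{(0)}$ and $\phi^{(1)}$ on $r/2\le|x|\le3r/4$, by finite speed of propagation. We use it to extend both solutions to $|x|\ge r/2$. This proves Theorem \ref{thm}.\qed

\appendix
\section{The existence of the unstable mode}

We prove Lemma \ref{floq}. Let $B$ be smooth, even and $2\pi$-periodic, with $B_1=\f1{2\pi}\int_0^{2\pi}B\cos\tau\,d\tau>0$. We seek a real $H^5$ function $P$, which changes sign under translation by $2\pi$ in either variable, such that
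$$(\p_z-\ga)(\p_\tau-\ga)P+\tfrac14(1+aB\cos z)P=0 .$$
On this space $(\p_z-\ga)^{-1}(\p_\tau-\ga)^{-1}$ is compact and analytic in small $\ga$. Applying it gives a Fredholm equation of index zero. At $a=\ga=0$, the original operator multiplies $e^{i(jz+l\tau)/2}$, with $j,l$ odd, by $(1-jl)/4$. So the kernel consists of the functions $\operatorname{Re}(\mathsf ce^{i(z+\tau)/2})$, $\mathsf c\in\mathbb C$. The Lyapunov--Schmidt reduction gives the real linear equation
$$-i\ga\mathsf c+\tfrac18aB_1\bar{\mathsf c}+O\big((a^2+\ga^2)|\mathsf c|\big)=0 .$$
For $\ga=ag$, its determinant is $a^2(g^2-B_1^2/64+O(a))$. By the implicit function theorem, there is a solution with
$$\ga=\tfrac18aB_1+O(a^2),\qquad P=\cos\big(\tfrac{z+\tau}2-\tfrac\pi4\big)+O(a).$$
This gives (2) for small $a>0$.

On antiperiodic functions, $e^{\ga\tau}Ie^{-\ga\tau}$ converges as $\ga\to0$ to the operator $I_0$, where $-I_0g$ is the antiperiodic primitive of $Bg$. So, as $a\to0$, $\mathcal I$ tends to
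$$\mathcal I_0(B)=\Big(I_0\big(2\cK I_0[\cK,I_0]-[\cK,I_0]I_0\cK\big)\cos(\tfrac\tau2-\tfrac\pi4)\Big)(0),$$
which is continuous in $B$ for the uniform norm.

Take first $B=\f12-a_0(1-\cos\tau)$ with small $a_0>0$. Then $I_0e^{ij\tau/2}=\f ije^{ij\tau/2}+O(a_0)$ for odd $j$, and
$$\cK=1+O(a_0),\qquad[\cK,I_0]e^{i\tau/2}=-2a_0\sum_{j=\pm2}\f{ij}{1+j}e^{i(1+j)\tau/2}+O(a_0^2).$$
Therefore
\begin{align*}
\mathcal I_0(B)&=-2a_0\operatorname{Re}\sum_{j=\pm2}e^{-i\pi/4}\,\f i{1+j}\cdot\f{ij}{1+j}\Big(\f{2i}{1+j}-i\Big)+O(a_0^2)\\
&=-\sqrt2\,a_0\sum_{j=\pm2}\f{j(j-1)}{(1+j)^3}+O(a_0^2)=\f{160\sqrt2}{27}a_0+O(a_0^2).
\end{align*}
Fix $a_0<\f1{10}$ for which this is nonzero. Now replace $B$ by $\f12-\int_0^\tau\mathfrak s^{p-1}$, where $\mathfrak s$ is smooth, odd, $2\pi$-periodic, nonnegative on $[0,\pi]$, zero near $0$, and uniformly close to $(a_0\sin\tau)^{1/(p-1)}$. Then (1) holds, $B_1>0$ and $\mathcal I_0(B)\ne0$. Choosing $a$ small gives (3).\qed

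\end{document}
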